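```latex
\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\uC}{\underline{\mathcal C}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Fuk}{Fuk}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Homological mirror symmetry with singular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

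\begin{document}

\begin{abstract}
We consider a Lagrangian torus fibration of a closed symplectic Calabi--Yau
manifold $M$ of any dimension, with a Lagrangian section and irreducible
singular fibres, whose base is covered by arbitrarily small integral affine
polytopes. We prove that the section generates the Fukaya category with
support near every fibre, and that its Floer cohomology is the structure
sheaf of a smooth proper non-archimedean Calabi--Yau manifold $Y$. We deduce
that the Fukaya category of $M$ embeds fully faithfully in the category of
perfect complexes on $Y$. We work with tautologically unobstructed
Lagrangians. All hypotheses hold for K3 surfaces with a nodal fibration and
a section, whatever the symplectic class, and for the Beauville--Mukai
hyperk\"ahler fourfolds of very general K3 surfaces of degree two.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

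Let $\pi\colon M\to B$ be a Lagrangian torus fibration, with singular
fibres, of a closed symplectic Calabi--Yau manifold, and let $L$ be a
Lagrangian section. The Strominger--Yau--Zaslow picture, in the form given
to it by Kontsevich and Soibelman \cite{KS}, predicts a dual fibration
$p\colon Y\to B$ of an analytic space over the Novikov field, and a fully
faithful functor
\[ \Fuk(M)\longrightarrow\Perf(Y) \]
taking $L$ to the structure sheaf. In this paper we prove this prediction
for a class of singular fibrations (see Theorems~\ref{thm-mirror}
and~\ref{thm-hms}). We use the Fukaya categories with supports of Abouzaid,
Groman and Varolgunes \cite{AGV}, to whom the local-to-global strategy is
due. Their descent theorem reduces the problem to a neighbourhood of a
fibre, and we supply the local theory. The result has two features:
\begin{enumerate}
\item The dimension of $M$ and the class of its symplectic form are
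arbitrary. No divisor or algebraic degeneration is used.
\item No local model of the singular fibres is prescribed, and no
wall-crossing is computed. The smoothness of $Y$ is a conclusion.
\end{enumerate}

The closest earlier result is Abouzaid's theorem \cite{Ab}, which gives the
embedding when there are no singular fibres. Mirror spaces over the regular
locus were built by Tu \cite{Tu} and Yuan \cite{Yu}. In dimension four,
Groman--Varolgunes \cite{GV} and Groman \cite{Gr} extend the mirror space
across singular fibres using symplectic cohomology; these are closed-string
results. For K3 surfaces with integral K\"ahler class, Hacking and Keating
\cite{HK} prove an equivalence of categories by deformation from a divisor
complement, following Seidel \cite{Se}; see also \cite{SS} for
Greene--Plesser mirrors and \cite{BH} for toric degenerations. We know of
no earlier mirror embedding for an irreducible compact hyperk\"ahler
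manifold of complex dimension greater than two.

\subsection{A description of the argument}

Any Lagrangian $N$ can be moved so that it is transverse to a given fibre,
singular or not. Near that fibre it is then a disjoint union of local
sections, each a Hamiltonian translate of $L$. We show that, modulo a small
power of the Novikov parameter, $N$ is the direct sum of these translates.
An iteration then corrects the direct sum to a twisted complex. This is a
counterpart, for closed manifolds, of the generation of wrapped Fukaya
categories by cocores \cite{CDGG,GPS}.

Next we compute the endomorphisms of $L$ with support over a polytope
$P\subset B$. There is an acceleration datum whose surviving chords all
have degree zero. Each facet of $P$ contributes a function, and a count of
chords shows that monomials in these functions form an orthonormal basis.
The algebra is therefore affinoid. Such bases appear for symplectic
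cohomology in \cite{Pa,GP}, and in exactly this form, in dimension four, in
\cite{Gr}. Concentration in degree zero is proved for wrapped Floer
cohomology near Kodaira fibres in \cite{Le}.

Finally, we apply local generation to the diagonal in
$\overline M\times M$. As in Ganatra's proof that wrapped categories are
smooth \cite{Ga}, this gives a finite resolution of the diagonal bimodule.
It implies that our affinoids are smooth and that restriction maps are open
immersions, so they glue to a space $Y$.

\subsection{Statement of the main results}

Let $\pi\colon M^{2n}\to B^n$ be a smooth map of closed connected
manifolds, with $M$ symplectic. We identify functions on $B$ with their
pullbacks, and write $\phi_g$ for the time-one flow of $g$. A smooth
function $\ell$ on an open subset of $B$ is \emph{affine} if $\phi_\ell$ is
the identity. At regular values of a Lagrangian fibration, these are the
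usual integral affine functions.

\begin{defin}\label{def-polytope}
A \emph{polytope} is a codimension zero submanifold with corners
$P\subset B$, diffeomorphic to a simple convex polytope, with two
properties. Each facet $P_j$ has a defining function $\ell_j$, negative on
the inner side, which is affine in a neighbourhood of $P_j$. Each vertex is
a regular value, at which the $n$ adjacent functions $\ell_j$ are integral
affine coordinates.
\end{defin}

Critical values are allowed both inside $P$ and on its boundary. Our
standing hypotheses are the following.
\begin{itemize}
\item[(H1)] Functions on $B$ Poisson commute, and $\pi$ has a Lagrangian
section $L$. In each fibre $F_b$, the set where $\pi$ is a submersion is
connected, and its complement lies in a countable union of submanifolds of
dimension less than $n$.
\item[(H2)] Every point of $B$ has a neighbourhood basis of polytopes.
\item[(H3)] The canonical bundle of $M$ is trivialized, and some tame
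almost complex structure has no non-constant spheres. The section $L$, and
the fibres over a dense set of regular values, are graded and
tautologically unobstructed: each bounds no non-constant stable disc for
some tame almost complex structure, which may depend on the Lagrangian.
\end{itemize}

Let $\Lambda_0\subset\Lambda$ be the Novikov ring and field over $\C$, with
$|T^\lambda|=e^{-\lambda}$. We use the background class $\pi^*w_2(B)$, so
that both $L$ and the fibres carry brane structures. A \emph{brane} is a
$\Z$-graded object of the categories $\Fuk_K$ of \cite{AGV}. For compact
$Q\subset B$ we write $\Fuk_Q$ for $\Fuk_{\pi^{-1}(Q)}$, and $HF_Q$ for the
cohomology of morphisms in $\Fuk_Q\otimes\Lambda$. We set
$\Fuk(M)=\Fuk_B\otimes\Lambda$.

\begin{thm}\label{thm-generation}
For every brane $N$ and every $b\in B$, there is a polytope $P$ with
$b\in\inte P$ such that $N$ is isomorphic in $\Fuk_P\otimes\Lambda$ to a
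finite twisted complex built from $L$.
\end{thm}

\begin{thm}\label{thm-mirror}
For every polytope $P$, the algebra $A_P=HF_P(L,L)$ is concentrated in
degree zero, commutative and affinoid. The spectra of these algebras, for
small $P$, glue to a smooth proper $\Lambda$-analytic space $Y$ of
dimension $n$ with trivial canonical bundle. There is a continuous
surjection $p\colon Y\to B$ which, in integral affine coordinates near any
regular value, is modelled on $(t_i)\mapsto(\log|t_i|)$ on the analytic
torus.
\end{thm}

\begin{thm}\label{thm-hms}
There is a cohomologically fully faithful $A_\infty$ functor
\[ \cF\colon\Fuk(M)\longrightarrow\Perf(Y),\qquad \cF(L)\simeq\cO_Y. \]
More generally, for all branes $N,N'$ and all compact $Q\subset B$,
\begin{equation}\label{eq-local-hms}
\varinjlim_V HF^*_{\overline V}(N,N')\cong
\varinjlim_V\Ext^*_{p^{-1}(V)}(\cF N,\cF N'),
\end{equation}
where $V$ runs over open neighbourhoods of $Q$.
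\end{thm}

\begin{cor}\label{cor-examples}
These theorems hold, with no further assumption, in the following cases.
\begin{enumerate}
\item $M$ is a closed symplectic four-manifold with a Lagrangian torus
fibration over a closed oriented surface, which has a Lagrangian section,
and whose singular fibres each have one critical point, of focus--focus
type. If $B=S^2$, then $Y$ is an analytic K3 surface.
\item $(M,\Omega)$ is the compactified Jacobian of the genus two linear
system on a very general K3 surface of degree two, with symplectic form
$\re\Omega$. This is a hyperk\"ahler fourfold of $K3^{[2]}$ type, and
$H^*(Y,\cO_Y)$ has rank one in degrees $0,2,4$ and vanishes otherwise.
\end{enumerate}
\end{cor}

\begin{rem}
We do not determine the essential image of $\cF$, and we do not claim that
$Y$ is algebraic. Hypothesis (H3) reflects the classical transversality
methods of \cite{AGV}. It is a real restriction for general Calabi--Yau
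threefolds.
\end{rem}

The paper is organized as follows. Section~\ref{sec-examples} checks the
hypotheses in the examples. Section~\ref{sec-prelim} recalls what we need
from \cite{AGV} and adds units and norms. Section~\ref{sec-decompose}
decomposes a brane which is a disjoint union near the support.
Section~\ref{sec-section} computes $A_P$ and proves
Theorem~\ref{thm-generation}. Sections~\ref{sec-mirror}
and~\ref{sec-functor} construct $Y$ and $\cF$. An appendix converts descent
into a statement about sheaf cohomology.

\section{Basic examples}\label{sec-examples}

\subsection{Polytopes from circle actions}

\begin{lem}\label{lem-slice}
Let $x=(x_1,\dots,x_l)$ be affine functions near $b$ which vanish at $b$
and have independent differentials, and put $\Sigma=\{x=0\}$. Suppose that
$b$ has arbitrarily small neighbourhoods $D\subset\Sigma$, diffeomorphic to
simple polytopes, whose facets are cut out by functions that are affine
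near them in $B$. Suppose that at each vertex these functions complete $x$
to integral affine coordinates. Then \textup{(H2)} holds at $b$.
\end{lem}
\begin{proof}
Add the inequalities $|x_a|\le\epsilon$ to those defining $D$. For small
$\epsilon$, Ehresmann's theorem applied to $x$ identifies the result with
$D\times[-\epsilon,\epsilon]^l$.
\end{proof}

The lemma applies at regular values, with $l=n$. It also applies, with $D$
an interval, if $x$ generates an effective action of an $(n-1)$-torus and
the curve $\Sigma$ contains no other critical value near $b$. This includes
the Harvey--Lawson singularities in every dimension, and focus--focus
fibres, which carry a circle action \cite{Zu}.

Consider case (1) of Corollary~\ref{cor-examples}. We have just checked
(H2), and (H1) is clear. The tangent planes to the fibres trivialize the
canonical bundle away from finitely many points, and this trivialization
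extends. The fibres and the section are graded for it. Simple discs on a
graded surface have virtual dimension $-1$, and spheres have virtual
dimension $-2$. Hence generic almost complex structures satisfy (H3); see
\cite[Lemma~8.4]{Se}.

\subsection{A hyperk\"ahler fourfold}

Let $(S,\Omega_S)$ be the double plane branched over a very general sextic,
and let $B=\C\mathbb P^2$ parametrize the preimages $C_b$ of lines. Each
$C_b$ is integral of arithmetic genus two. It is smooth, or has one node,
two nodes, or one cusp. The compactified Jacobian $\pi\colon M\to B$ is a
holomorphic Lagrangian fibration \cite{Mu}, with section
$b\mapsto\cO_{C_b}$. Its fibres are irreducible \cite{AIK}, which gives
(H1).

For (H3) we follow Solomon and Verbitsky \cite{SV}. Choose a hyperk\"ahler
metric, and let $J_\theta$ be the complex structure with K\"ahler form
$\re(e^{-i\theta}\Omega)$. It tames $\re\Omega$ for $|\theta|<\pi/2$. A
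non-constant $J_\theta$-holomorphic curve has
$\int\Omega\in e^{i\theta}\R_{>0}$. For spheres, and for discs on a given
holomorphic Lagrangian, this integral takes countably many values. So there
are no such curves for generic $\theta$. Holomorphic Lagrangians are
special Lagrangian, hence graded.

It remains to check (H2) at critical values. The form $\Omega$ pairs
$T_bB=H^0(C_b,\omega_{C_b})$ with the vertical tangent space by Serre
duality. After scaling $\Omega_S$, the affine functions are therefore the
$\re a_\gamma$, where $\gamma$ is a locally constant family of $1$-cycles
and $da_\gamma$ is integration over $\gamma$. We normalize $a_\gamma$ to
tend to $0$ at $b$. For a vanishing cycle, $a_\gamma$ is then the integral
of $\Omega_S$ over a small chain bounding $\gamma$. At a node this is a
unit times the smoothing parameter. We use a symplectic basis
$\alpha_1,\beta_1,\alpha_2,\beta_2$. When the normalization of $C_b$ is an
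elliptic curve, $\alpha_2$ and $\beta_2$ come from it.

\emph{One node.} Let $\alpha_1$ be the vanishing cycle, and take
$x=\re(a_{\alpha_1},a_{\alpha_2},a_{\beta_2})$. A section of $\omega_{C_b}$
with no residue and with imaginary periods is zero. Thus $x$ and
$\operatorname{Im}a_{\alpha_1}$ are real coordinates. The curve $\Sigma$
meets the discriminant $\{a_{\alpha_1}=0\}$ only at $b$, and $D$ is an
interval.

\emph{Two nodes.} Let $\alpha_1,\alpha_2$ be the vanishing cycles. A
section of $\omega_{C_b}$ is determined by its residues, so
$a_{\alpha_j}=x_j+iq_j$ are holomorphic coordinates. By the usual period
asymptotics at a node, $a_{\beta_j}$ is
$\pm\frac1{2\pi i}a_{\alpha_j}\log a_{\alpha_j}$ plus a holomorphic
function. On $\Sigma=\{x_1=x_2=0\}$, with a suitable sign,
\[
\pm\frac{2\pi\re a_{\beta_j}(\epsilon q)}{\epsilon\log(1/\epsilon)}
\longrightarrow q_j\qquad(\epsilon\to0)
\]
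in $C^1$ on compact subsets of $\{q_j\ne0\}$. Level sets of branches of
$\re a_{\beta_1}$ and $\re a_{\beta_2}$ thus bound arbitrarily small
squares $D$.

\emph{One cusp.} Near the cusp the family is $\eta^2=\xi^3+c\xi+u$, with
$c,u$ holomorphic functions vanishing at $b$. The linear system has no base
points, so $du\neq0$. The kernel of $du$ consists of the holomorphic forms
on the normalization. Hence $x=\re(a_{\alpha_2},a_{\beta_2})$ and $u$ are
coordinates on $B$, and $u$ is a coordinate on $\Sigma$. Rescale $B$ by
$\epsilon$ and $(\xi,\eta)$ by $(\epsilon^{1/3},\epsilon^{1/2})$. For
$\gamma$ in the vanishing lattice $\langle\alpha_1,\beta_1\rangle$, the
functions $\epsilon^{-5/6}a_\gamma$ converge with their derivatives, away
from $u=0$, to the periods $\kappa_\gamma u^{5/6}$ of $\eta^2=\xi^3+u$. The
numbers $\kappa_\gamma$ form a hexagonal lattice. In the coordinate
$u^{5/6}$, the plane is a union of five sectors of angle $\pi/3$. The
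inequalities $\re(\kappa_\gamma u^{5/6})\le1$, for the shortest
$\kappa_\gamma$, cut out a pentagon in which adjacent sides correspond to a
lattice basis. For small $\epsilon$ this gives pentagons $D\subset\Sigma$.

Lemma~\ref{lem-slice} now gives (H2). Finally, $S^2$ and $\C\mathbb P^2$
have Morse functions with only even indices. A small multiple of such a
function computes $HF_B(L,L)\cong H^*(B;\Lambda)$, which is $H^*(Y,\cO_Y)$
by Theorem~\ref{thm-hms}. This deduces Corollary~\ref{cor-examples} from
the three theorems.

\section{Preliminaries from Floer theory with supports}\label{sec-prelim}

\subsection{The categories with support}

Write $\cC_K(N,N')$ for the morphism complex of $\Fuk_K$. We use the
following facts from \cite[Theorems~1.2--1.4 and Sections~6--7]{AGV}.
\begin{itemize}
\item[(A1)] In each degree, $\cC_K(N,N')$ is a complete torsion-free
$\Lambda_0$-module. Restriction to a smaller support is a strict $A_\infty$
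functor, and these functors compose strictly.
\item[(A2)] For each admissible Hamiltonian $H$ which is negative on $K$,
there is a chain map $\iota_H\colon CF(N,N';H)\to\cC_K(N,N')$. Up to
homotopy, these maps are compatible with restriction, monotone
continuation, and the triangle products of monotone data. For $E<\infty$,
any acceleration datum $(H_k)$ gives
\[ H^*(\cC_K/T^E)=\varinjlim_k H^*(CF(H_k)/T^E). \]
\item[(A3)] The Mayer--Vietoris property holds for the preimages of any two
compact subsets of $B$.
\end{itemize}
The maps $\iota_H$ are inclusions of summands of simplicial degree zero in
the bar construction defining $\cC_K$. The homotopies lie in simplicial
degree one. Continuation from $H$ to $H+c$ is multiplication by $T^c$.

All further moduli spaces below have dimension at most one. Their
transversality and compactness are treated as in \cite[Sections~4--5]{AGV}.
We allow $E=\infty$, meaning that no quotient is taken.

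\subsection{Degenerate Hamiltonians}

For $h\in C^\infty(M)$, put
\[ HF^E(N,N';h)=\varprojlim_{H>h}H^*(CF(N,N';H)/T^E). \]
The limit may be computed on a sequence converging to $h$ in $C^\infty$. If
$h\le h'$, there is a map $HF^E(h)\to HF^E(h')$.

Fix a Poisson commutative space of functions on $M$ containing the
constants. A \emph{model datum} on a punctured disc is a $1$-form $\cK$
with values in this space, which vanishes along the boundary, has the form
$h_i\,dt$ on each end, and satisfies $d\cK\ge0$. Given such a datum, raise
the output Hamiltonian by $\epsilon>0$ and make a generic perturbation
which is small compared with $\epsilon$. The curvature $R$ of the result
satisfies $\int\min_MR>0$. Topological energy then bounds geometric energy
\cite[Appendix~B]{AGV}, and the count of solutions is defined over
$\Lambda_0$. The same applies to compact families of model data.

Model data with given ends form a convex set. They therefore induce
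well-defined operations on the groups $HF^E(h)$, and gluing corresponds to
composition. We need three instances.
\begin{enumerate}
\item The half-plane with $\cK=0$ gives a class $e\in HF^E(N,N;0)$. For
$h\ge0$, its image in $HF^E(N,N;h)$ is computed by $\cK=h\beta$, where
$d\beta\ge0$ and $\int d\beta=1$.
\item On the triangle, let $\alpha_i$ be a closed form which vanishes along
the boundary, equals $dt$ on the $i$th input and on the output, and
vanishes on the other input. For commuting $h_1,h_2$, the datum
$h_1\alpha_1+h_2\alpha_2$ gives a product
\[ HF^E(h_2)\otimes HF^E(h_1)\to HF^E(h_1+h_2). \]
By gluing, it is associative and has unit $e$.
\item Changing gauge by the flow of $g\in C^\infty(M)$ turns $e$ into
classes
\[ c_g\in HF^E(N,\phi_gN;g),\qquad c_{-g}\in HF^E(\phi_gN,N;-g), \]
where $\phi_gN$ carries the transported brane data. The form
$\alpha_1-\alpha_2$ is exact, so a change of gauge turns $e\cdot e=e$ into
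$c_{-g}c_g=e$ and $c_gc_{-g}=e$.
\end{enumerate}

\subsection{Units and norms}

Hamiltonians in (A2) are strictly negative on $K$, so units exist only
after multiplication by $T^\epsilon$ (compare \cite{TV}). We borrow the
language of almost ring theory. An \emph{almost morphism modulo $T^E$} is a
family $x_\epsilon\in H^*(\cC_K(N,N')/T^E)$, indexed by $\epsilon>0$, with
$x_{\epsilon+\epsilon'}=T^{\epsilon'}x_\epsilon$. Almost morphisms compose
by $(xy)_{\epsilon+\epsilon'}=x_\epsilon y_{\epsilon'}$, and form a
category $\cH^E_K$. If $h\le0$ on $K$, there is a map
\begin{equation}\label{eq-almost}
HF^E(N,N';h)\to\cH_K^E(N,N'),\qquad x_\epsilon=\iota_{H-\epsilon}(x_H)
\quad\text{for }h<H<h+\epsilon .
\end{equation}
Its image is divisible by $T^c$ if $h\le-c$ on $K$.

This map respects products. Indeed, the triangle data of \cite{AGV} have
the form $H\alpha$ with $\alpha$ closed. Take
$\alpha=\frac12(\alpha_1+\alpha_2)$, and let $H$ increase from $2h_i$ at
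the inputs to a smooth function of $(h_1,h_2)$ slightly above
$2\max(h_1,h_2)$. This is a model datum, so it computes our product
followed by continuation.

\begin{lem}\label{lem-nakayama}
Let $C$ be a complex of complete torsion-free $\Lambda_0$-modules, and let
$0\le c<E$. If $T^c$ kills $H^*(C/T^E)$, then it kills $H^*(C)$.
\end{lem}
\begin{proof}
For a cycle $x$, write $T^cx=dy+T^{E-c}(T^cx')$. Then $x'$ is a cycle.
Repeat with $x'$ and sum the resulting series.
\end{proof}

\begin{lem}\label{lem-units}
\begin{enumerate}
\item For $E<\infty$, every class in $H^*(\cC_K/T^E)$ is divisible by a
positive power of $T$, and $e_\epsilon$ acts on it as $T^\epsilon$.
\item The category $\Fuk_K\otimes\Lambda$ is cohomologically unital.
\item If $|g|\le c$ on $K$, then $N$ and $\phi_gN$ are related by almost
morphisms whose composites are $T^{2c}e$. In particular, they are
isomorphic in $\Fuk_K\otimes\Lambda$.
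\end{enumerate}
\end{lem}
\begin{proof}
By (A2), a class comes from some $H$ which is negative on $K$. Choose $h$
with $h\le0$ on $K$ and $H<h-\epsilon'$. The class is then $x_{\epsilon'}$
for some $x\in HF^E(h)$, and (1) follows. By (1) and
Lemma~\ref{lem-nakayama}, the cone of multiplication by $e_\epsilon$ has
torsion cohomology. So the idempotent $T^{-\epsilon}e_\epsilon$ acts
invertibly over $\Lambda$, which proves (2). For (3), apply
\eqref{eq-almost} to $c_{\pm g}$, regarded as classes for the Hamiltonians
$\pm g-c$.
\end{proof}

We call $(N,N')$ \emph{pure} over $K$ if $H^*(\cC_K(N,N')/T^E)$ is
concentrated in degree zero for some finite $E>0$.

\begin{lem}\label{lem-pure}
For a pure pair, $H=H^*(\cC_K)$ is a complete torsion-free module in degree
zero, and $H^*(\cC_K/T^E)=H/T^EH$ for all $E$. It is the open unit ball of
the Banach norm $|x|_K=\inf\{e^\lambda:T^\lambda x\in H\}$ on
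$H\otimes\Lambda$. Every almost morphism $x$ modulo $T^{2E}$ has a
\emph{lift} $\tilde x$, with $|\tilde x|_K\le1$ and
$T^\epsilon\tilde x\equiv x_\epsilon$ modulo $T^EH$ for all $\epsilon$.
\end{lem}
\begin{proof}
Let $E_0$ be as in the definition. By induction on $k$, the cohomology
modulo $T^{kE_0}$ lies in degree zero and the reduction maps are onto. So
$H$ is the inverse limit of these groups. It is torsion-free because
$H^{-1}(\cC_K/T^{E_0})=0$, and the formula for $H^*(\cC_K/T^E)$ follows.
Lemma~\ref{lem-units}(1) shows that elements of $H$ have norm less than
one. For the last claim, choose representatives $\tilde x_\epsilon\in H$
and put $\tilde x=T^{-E}\tilde x_E$. For $\epsilon<E$ we have
$T^\epsilon\tilde x-\tilde x_\epsilon\in T^{E+\epsilon}H$.
\end{proof}

These norms are submultiplicative, and restriction does not increase them.

\section{Decomposing a brane near the support}\label{sec-decompose}

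The fibration plays no role in this section.

\subsection{The decomposition at low energy}

Let $N,N_1,\dots,N_r$ be branes, with $r\ge0$, and let $O\subset M$ be
open. Suppose that
\begin{equation}\label{eq-union}
N\cap O=(N_1\cap O)\sqcup\dots\sqcup(N_r\cap O),
\end{equation}
compatibly with gradings, orientation data and local systems. The almost
complex structures of the branes need not agree. Let $\sigma\ge0$ be a
smooth function with $\{\sigma\le1\}\subset O$.

\begin{prop}\label{prop-locality}
Let $\rho$ be a sufficiently small positive multiple of $\sigma$. There are
$\hbar>0$ and degree zero classes $a_i\in HF^\hbar(N_i,N;\rho)$ and
$b_i\in HF^\hbar(N,N_i;\rho)$ such that, in the groups $HF^\hbar(2\rho)$,
\[ b_ia_i=e,\qquad b_ia_j=0\ \ (i\ne j),\qquad \textstyle\sum_ia_ib_i=e. \]
In particular, $N\cong\bigoplus N_i$ in $\cH^\hbar_K$ whenever $\sigma$
vanishes on $K$.
\end{prop}

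\begin{proof}
\textbf{Step 1: A level set without chords.} Choose a regular value
$c\in(0,1)$ of $\sigma|_N$. Along $N\cap\{\sigma=c\}$, the field $X_\sigma$
is nowhere tangent to $N$. Put $\rho=\eta\sigma$ with $\eta$ small. Then no
chord of $\rho$ or $2\rho$ with ends on $N$ lies in $\{\sigma=c\}$. Also,
no such chord in $\{\sigma\le c\}$ joins two different $N_i$.

\textbf{Step 2: A common almost complex structure.} Choose a smooth simplex
of tame almost complex structures whose vertices are those of our branes.
By Gromov compactness, there is a positive lower bound for the area of
non-constant discs and spheres for all structures near this simplex. Take
$\hbar$ below this bound. Modulo $T^\hbar$ no bubbling occurs. The
complexes, units and products are then defined for arbitrary
domain-dependent structures near the simplex, with no constraint along the
boundary, and continuation identifies the different choices. We may thus
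compute with small perturbations of a single structure $J$. We use the same
perturbed data for all boundary labels.

\textbf{Step 3: Confinement.} Consider the model data on the strips and
half-planes for $\rho$ and $2\rho$, and on the triangle with inputs
$\rho,\rho$. Each has the form $\rho\beta$ for a real $1$-form $\beta$. We
claim that, for small $\hbar$ and all sufficiently small perturbations, no
solution of energy less than $\hbar$ meets $\{\sigma=c\}$.

Otherwise there are solutions $u_\nu$, with energies and perturbations
tending to zero, and points $z_\nu$ with $\sigma(u_\nu(z_\nu))=c$. There is
no bubbling. After a translation, if $z_\nu$ escapes into an end, a
subsequence converges on compact sets to a map with $du=X_\rho\otimes\beta$
which meets $\{\sigma=c\}$. Then $\sigma\circ u\equiv c$. A cross-section
of an end gives a chord in this level set, contrary to Step~1.

The claim also covers the continuation maps in the inverse limits defining
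$HF^\hbar$, because their data are small perturbations of those on strips.

\textbf{Step 4: Conclusion.} Modulo $T^\hbar$, each complex splits into the
part generated by chords in $\{\sigma<c\}$ and the part generated by the
other chords. Products respect this splitting. A half-plane in
$\{\sigma>c\}$ has topological energy at least $\eta c/2$, because of the
curvature term $\rho\,d\beta$. Taking $\hbar<\eta c/2$, we find that all
units lie in the inner parts.

The inner parts and their operations count curves contained in $O$. Let
$C_i$ be the inner part for $(N_i,N_i)$. By \eqref{eq-union} and Step~1,
the inner part is $C_i$ for $(N_i,N)$ and for $(N,N_i)$, and it is
$\bigoplus C_i$ for $(N,N)$. A boundary arc in $N\cap O$ stays on a single
$N_i$. Hence all products $C_i\otimes C_i\to C_i$ agree, products of $C_i$
with $C_j$ vanish for $i\ne j$, and the unit of $N$ is the sum of the units
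$e_i\in C_i$. Let $a_i$ and $b_i$ be copies of $e_i$. The relations follow
from $e_i\cdot e_i=e_i$.
\end{proof}

For $r=0$, Lemmas~\ref{lem-units}(1) and~\ref{lem-nakayama} show that
morphism complexes to or from a brane disjoint from $K$ are acyclic, as in
\cite[Proposition~2.3]{AGV}.

\subsection{Lifting the decomposition}

The next argument is a quantitative form of Fukaya's construction of
bounding cochains from cyclic elements \cite{Fu}.

\begin{prop}\label{prop-lift}
Suppose that $X=\bigoplus N_i$ is isomorphic to $N$ in $\cH_K^\hbar$.
Suppose there are integers $d_i$ such that $T^{\hbar/8}$ kills
$H^1(\cC_K(N_i,N_j)/T^{\hbar/2})$ whenever $d_j\le d_i$. Then $N$ is
isomorphic in $\Fuk_K\otimes\Lambda$ to a twisted complex $(X,\delta)$, in
which $\delta$ has components $N_i\to N_j$ only for $d_j>d_i$.
\end{prop}

\begin{proof}
Take the component of the isomorphism at $\epsilon=\hbar/32$, and represent
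it by $a\in\cC_K^0(X,N)$. Then $\mu^1a$ is divisible by $T^\hbar$. On
cohomology modulo $T^{\hbar/2}$, composition with $a$ has kernel and
cokernel killed by $T^{2\epsilon}$. Therefore, for every brane $N'$,
\begin{equation}\label{eq-cone}
T^{\hbar/8}\text{ kills }H^*\operatorname{Cone}\bigl(
\cC_K(N',X)/T^{\hbar/2}\xrightarrow{\ a\ }\cC_K(N',N)/T^{\hbar/2}\bigr).
\end{equation}

Consider the following $A_\infty$ subalgebras of the endomorphisms of
$X\oplus N[-1]$:
\[
\cT=\cC_K(X,X\oplus N[-1]),\qquad
\cT^+=\bigoplus_{d_j>d_i}\cC_K(N_i,N_j)\oplus\cC_K(X,N[-1]).
\]
Modulo $T^{\hbar/2}$, both have the differential $D=\mu^1+\mu^2(a,\cdot)$.
By \eqref{eq-cone}, $T^{\hbar/8}$ kills the cohomology of $\cT$. By
hypothesis, it kills the first cohomology of $\cT/\cT^+$. So $T^{\hbar/4}$
kills $H^2(\cT^+/T^{\hbar/2},D)$.

For $\beta\in\cT^+$ of degree one, put
$\Phi(\beta)=\sum_k\mu^k(\beta,\dots,\beta)$. This sum is finite, and the
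$A_\infty$ relations give $\mu^1_\beta\Phi(\beta)=0$ for the deformed
operator $\mu^1_\beta$. Suppose that $\beta\equiv a$ modulo $T^{\hbar/2}$
and that $\Phi(\beta)=T^E\Psi$ with $E\ge\hbar$. This holds initially for
$\beta=a$. Modulo $T^{\hbar/2}$ we have $\mu^1_\beta=D$, so $D\Psi=0$ and
$T^{\hbar/4}\Psi=D\xi$ for some $\xi\in\cT^+$. Put
$\beta'=\beta-T^{E-\hbar/4}\xi$. Then
\[
\Phi(\beta')=T^E\Psi-T^{E-\hbar/4}\mu^1_\beta\xi+O(T^{2E-\hbar/2})
=O(T^{E+\hbar/4}),
\]
and still $\beta'\equiv a$ modulo $T^{\hbar/2}$.

The iteration converges to a solution $\beta=\delta+\tilde a$ of
$\Phi(\beta)=0$. Thus $(X,\delta)$ is a twisted complex, and $\tilde a$ is
a closed morphism from it to $N$. By \eqref{eq-cone} and
Lemma~\ref{lem-nakayama}, $\tilde a$ induces an isomorphism over $\Lambda$
on the cohomology of morphisms out of every brane. By Yoneda's lemma it is
an isomorphism.
\end{proof}

\section{Computing the endomorphisms of the section}\label{sec-section}

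\subsection{Collars of a polytope}

Covectors at $b$ act on $F_b$ by commuting flows, and the orbits of
submersive points are open. By (H1), the map
\begin{equation}\label{eq-exp}
T^*B\to M,\qquad \xi\in T_b^*B\mapsto\xi\cdot L(b)
\end{equation}
is therefore a local symplectomorphism onto the submersive locus. The
preimage $\Pi$ of $L$ is closed, is \'etale over $B$, and meets each
$T_b^*B$ in a discrete subgroup. Note also that the time-one flow of an
affine function does not shift gradings, since the flow preserves a graded
fibre.

Fix a polytope $P$, and write $P_I=\bigcap_{j\in I}P_j$. Near a non-empty
face $P_I$, the functions $\ell_j$ with $j\in I$ generate an action of
$(\R/\Z)^I$. This action is free at the points of $L$. Indeed, fix
$\tau\in\R^I$ and consider the closed set where $\sum\tau_jd\ell_j\in\Pi$.
If it is non-empty, then $\tau$ is rational by discreteness, say
$q\tau\in\Z^I$. Extend the covector at one of its points to a local section
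$\xi$ of $\Pi$. Then $q\xi$ and $\sum q\tau_jd\ell_j$ are sections of $\Pi$
which agree at a point, hence nearby. The set is thus open, so it contains
a vertex, and there Definition~\ref{def-polytope} forces $\tau\in\Z^I$.

Extend each $\ell_j$ to a smooth function on $B$, negative on
$P\setminus P_j$. For small $w$, let $P^w$ be the nearby polytope defined
by $\ell_j\le w$. Fix $w>0$ so small that:
\begin{itemize}
\item $\ell_j$ is affine on a contractible neighbourhood of
$P^{4w}\cap\{\ell_j\ge-4w\}$;
\item if $b\in P^{4w}$ and $\ell_j(b)\ge-4w$ for all $j\in I$, then
$P_I\neq\emptyset$ and $(\R/\Z)^I$ acts freely at $L(b)$.
\end{itemize}
Let $\mathsf M$ be the set of tuples $m=(m_j)$ of non-negative integers
whose support $I$ satisfies $P_I\ne\emptyset$. Let $\mathsf M_k$ be the
finite subset where all $m_j\le k$.

\subsection{An acceleration datum}

\begin{prop}\label{prop-count}
The pair $(L,L)$ is pure over $P$. Moreover, let $G$ be a continuous
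function on $B$ which is positive outside $P$ and equals
$\sum_j\max(\ell_j,0)$ on $P^{4w}$. For all sufficiently small $\hbar>0$,
the following holds for every $k$. Any finite set of classes in
$H^0(\cC_P(L,L)/T^\hbar)$ coming from Hamiltonians $H<(k+\frac12)G$ lies in
a submodule generated by $|\mathsf M_k|$ elements.
\end{prop}

\begin{proof}
\textbf{Step 1: The Hamiltonians.} Let $\psi_k$ be a smooth function which
vanishes on $(-\infty,0]$, has $\psi_k''>0$ on $(0,\eta_k)$, and has slope
$k+\frac12$ on $[\eta_k,\infty)$, where $\eta_k<w$ is small. On $P^{4w}$
consider $h=\sum_j\psi_k(\ell_j)$. By freeness, there is a chord over $b$
exactly when all the numbers $m_j=\psi_k'(\ell_j(b))$ are integers. The
chords thus form disjoint compact families $Z_m$, indexed by
$m\in\mathsf M_k$. If $I$ is the support of $m$, then $Z_m$ is given by
fixing $\ell_j$ for $j\in I$ and requiring $\ell_j\le0$ for $j\notin I$. It
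is diffeomorphic to $P_I$.

Near $Z_m$, the function $f=h-\sum m_j\ell_j$ has the same time-one flow as
$h$, and $df=0$ on $Z_m$. The chords of a small perturbation near $Z_m$ are
therefore its critical points. Use product coordinates
$((\ell_j)_{j\in I},y)$ near $Z_m$, in which $Z_m$ is a convex polytope in
the $y$ variables with $0$ in its interior. The radial field in $y$ points
outward along its facets, so its derivative on $f$ is non-negative near
$Z_m$. Near $y=0$, the function $f$ is a strictly convex function of
$(\ell_j)_{j\in I}$ alone. Hence $f+\eta|y|^2$ has a unique critical point,
a non-degenerate minimum. The linearized flow there is a shear by the
Hessian, so the chord has degree zero.

Make this perturbation, cut off and with $\eta$ small, near each $Z_m$. Add
a small constant, and extend generically to a function $h_k$ on $B$. We may
arrange that $h_k$ is admissible and that
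\[ (k+\tfrac12)G-2\epsilon_k<h_k<(k+\tfrac12)G-\epsilon_k, \]
for any prescribed sequence with $0<2\epsilon_{k+1}<\epsilon_k$. Then
$(h_k)$ is an acceleration datum for $P$, and $h_{k+1}-h_k>G$. The function
$h_k$ has $|\mathsf M_k|$ \emph{inner} chords, which lie over $P^w$ and
have degree zero. Its remaining \emph{outer} chords lie over the complement
of $P^{4w}$. We keep all almost complex structures close to that of $L$, so
that the associated metrics are uniformly equivalent.

\textbf{Step 2: Paths meeting a shell.} Put
$S=P^{3w}\setminus\inte P^{2w}$. We claim there is $c>0$, independent of
$k$ and of the choices in Step~1, such that every path $v$ with ends on $L$
which meets $\pi^{-1}(S)$ satisfies
\begin{equation}\label{eq-gap}
\int_0^1|\dot v-X_{h_k}(v)|^2\,dt\ge c.
\end{equation}
Suppose the integral is small. Since $X_{h_k}$ is vertical, $\pi\circ v$ is
short, and stays near a point $b\in S$. Let $I=\{j:\ell_j(b)\ge-2w\}$, and
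define a path in $(\R/\Z)^I$ by $\tau_j(t)=\int_0^t\psi_k'(\ell_j(v))$. The
velocity of $\tau(t)^{-1}v(t)$ is bounded by a constant times
$|\dot v-X_{h_k}|$, because the torus is compact. So $\tau(1)$ moves $L(b)$
by a small distance. But $\ell_j(b)\ge2w$ for some $j$, and for this index
$\tau_j(1)=\frac12$. This contradicts freeness, by compactness of $S$.

\textbf{Step 3: Outer chords die.} We adapt the crossing energy argument of
Usher and Hein \cite{Us,He}. Use the continuation datum
$h_k+\beta(s)(h_{k+1}-h_k)$, where $\beta$ increases from $0$ to $1$ on
$[0,1]$. A perturbation for regularity can be taken too small to affect the
estimates. Let $u$ be a solution whose input is an outer chord, and let $E$
be its geometric energy. Choose $\kappa\colon B\to[0,1]$ equal to $0$ on
$P^{2w}$ and to $1$ outside $P^{3w}$, and put
\[
\bar\kappa(s)=\int_0^1\kappa(u(s,t))\,dt,\qquad
\mathcal E(s)=\int_0^1|\partial_su|^2\,dt.
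\]
We have $|\bar\kappa'|\le C\mathcal E^{1/2}$, and $\bar\kappa'(s)=0$ unless
$u(s,\cdot)$ meets $\pi^{-1}(S)$. For $s\le0$, inequality \eqref{eq-gap}
gives $|\bar\kappa'|\le Cc^{-1/2}\mathcal E$. Since
$\bar\kappa(-\infty)=1$, we obtain
\[ \bar\kappa(s)\ge1-Cc^{-1/2}E-CE^{1/2}\qquad(0\le s\le1). \]
On the other hand $h_{k+1}-h_k\ge g_0\kappa$, where $g_0>0$ is the minimum
of $G$ outside $\inte P^{2w}$. The topological energy of $u$ is thus at
least $E+g_0\int\beta'\bar\kappa\,ds$. This is bounded below by a constant
$\hbar_0>0$ independent of $k$ and of the choices in Step~1.

\textbf{Step 4: Conclusion.} For $\hbar\le\hbar_0$, continuation kills all
outer chords modulo $T^\hbar$. The complex $\varinjlim CF(h_k)/T^\hbar$ is
therefore concentrated in degree zero, and the image of $CF(h_k)$ in it has
$|\mathsf M_k|$ generators. Finitely many given Hamiltonians
$H<(k+\frac12)G$ lie below $h_k$ if $\epsilon_k$ is small. Now apply (A2).
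\end{proof}

By Lemma~\ref{lem-pure}, $A_P=HF_P(L,L)$ is a Banach algebra in degree
zero.

\subsection{Characters and facet functions}

Call a regular value $b$ \emph{good} if $F_b$ supports a brane, and fix
one. Good points are dense by (H3). Since $L$ meets $F_b$ transversely in
one point, $H^*\cC_B(L,F_b)$ is a copy of the maximal ideal of $\Lambda_0$.
If $b\in\inte P$, then (A3) and the vanishing for disjoint supports
identify it with $H^*\cC_P(L,F_b)$. Composition thus defines a character
$\chi_b\colon A_P\to\Lambda$. It is compatible with restriction, and
\begin{equation}\label{eq-char}
|\chi_b(f)|\le|f|_Q\quad\text{for every polytope $Q\subset P$ with
$b\in\inte Q$.}
\end{equation}

The branes $L$ and $\phi_{\ell_j}L$ agree over a contractible neighbourhood
of $C_j=P^{4w}\cap\{\ell_j\ge-w\}$. Apply Proposition~\ref{prop-locality}
to them, with a function $\rho_j\le w/2$ on $B$ that vanishes on $C_j$.
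Composing the resulting classes with $c_{\pm\ell_j}$, we obtain, for some
$\hbar>0$,
\begin{equation}\label{eq-monomial}
z_j\in HF^{2\hbar}(L,L;\ell_j+\rho_j),\quad
z_j'\in HF^{2\hbar}(L,L;-\ell_j+\rho_j),\quad z_jz_j'=e.
\end{equation}
The function $g_j=\ell_j+\rho_j$ equals $\ell_j$ on $C_j$, and is at most
$-w/2$ on the rest of $P^{4w}$. In particular $g_j\le0$ on $P$, with
equality exactly on $P_j$. So $z_j$ defines an almost morphism over $P$.
Let $\zeta_j\in A_P$ be a lift, as in Lemma~\ref{lem-pure}. By the
divisibility noted after \eqref{eq-almost}, every polytope $Q\subset P$
satisfies
\begin{equation}\label{eq-upper}
|\zeta_j|_Q\le\max\bigl(e^{\max_Qg_j},e^{-\hbar}\bigr).
\end{equation}

For a good point $b\in\inte P$ with $\ell_j(b)>-\min(w,\hbar)$, we have
\begin{equation}\label{eq-exact}
|\chi_b(\zeta_j)|=e^{\ell_j(b)}.
\end{equation}
The upper bound follows from \eqref{eq-char} and \eqref{eq-upper}. For the
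lower bound, take a small polytope $Q$ around $b$, and put
$c=\max_Q(-\ell_j)<\hbar$. Regard $z_j'$ as a class for $-\ell_j+\rho_j-c$.
It has a lift $\zeta'\in A_Q$ of norm at most one, and
$|\zeta_j\zeta'-T^c|_Q\le e^{-\hbar}$. Hence $|\chi_b(\zeta_j)|\ge e^{-c}$.
Now shrink $Q$.

\begin{prop}\label{prop-basis}
The monomials $\zeta^m=\prod_j\zeta_j^{m_j}$, for $m\in\mathsf M$, form an
orthonormal basis of $A_P$. The algebra $A_P$ is commutative and affinoid,
with affinoid generators $\zeta_j$, and its norm is the spectral norm. Its
reduction is the Stanley--Reisner ring
\[ \C[\zeta_j]\big/\bigl(\textstyle\prod_{j\in I}\zeta_j:
P_I=\emptyset\bigr). \]
\end{prop}

\begin{proof}
Fix an order of the factors until commutativity is proved.

\emph{Orthonormality.} Let $f=\sum c_m\zeta^m$ be a finite sum with
$\max|c_m|=1$. Choose a vertex $P_I$ such that $I$ contains the support of
some $m$ with $|c_m|=1$. Let $b\in\inte P$ be a good point near this
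vertex. By \eqref{eq-upper}, the terms not supported in $I$ have $|\chi_b|$
bounded away from one. By \eqref{eq-exact}, the other terms have
$|\chi_b|=|c_m|\exp\sum m_j\ell_j(b)$. The non-zero numbers among these are
distinct for $b$ in a dense open set, because $(\ell_j)_{j\in I}$ are
coordinates. Letting $b$ approach the vertex gives
\begin{equation}\label{eq-sup}
|f|_P=\sup_b|\chi_b(f)|=\max_m|c_m|.
\end{equation}

\emph{Spanning.} Apply Proposition~\ref{prop-count} to
$G=\sum_j\max(g_j,0)+\operatorname{dist}(\cdot,P^{4w})$, decreasing $\hbar$
if necessary. Let $H\subset A_P$ be the open unit ball, and let $f\in H$.
Modulo $T^\hbar$, the class $f$ comes from a Hamiltonian below
$(k+\frac12)G$ for some $k$. So does $T^{\hbar/2}\zeta^m$ for each
$m\in\mathsf M_k$, since $\prod z_j^{m_j}$ is a class for
$\sum m_jg_j\le kG$.

There are therefore $|\mathsf M_k|$ elements $u_a\in H$ whose span contains
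all these classes modulo $T^\hbar H$. Write
\[ T^{\hbar/2}\zeta^m\equiv\textstyle\sum_aC_{ma}u_a\pmod{T^\hbar H}, \]
with $C$ a square matrix over $\Lambda_0$. By orthonormality,
$|vC|\ge e^{-\hbar/2}$ for every row vector $v$ of norm one. Hence $C$ is
invertible over $\Lambda$, and $|C^{-1}|\le e^{\hbar/2}$. So each $u_a$,
and therefore $f$, lies in the span of the monomials plus $T^{\hbar/2}H$.
Iterating shows that the span is dense.

Now \eqref{eq-sup} holds on all of $A_P$. Thus characters separate
elements, and $A_P$ is commutative with a power-multiplicative norm. It is
a quotient of the Tate algebra on the $\zeta_j$. If $P_I=\emptyset$, then
$\prod_{j\in I}\zeta_j$ has norm less than one by \eqref{eq-upper} and
\eqref{eq-sup}. This identifies the reduction.
\end{proof}

\subsection{Proof of Theorem \ref{thm-generation}}

By (H1), Sard's theorem and Lemma~\ref{lem-units}(3), we may assume that
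$N$ misses the critical points in $F_b$ and is transverse to the rest of
$F_b$. Over a small ball $V$ around $b$, it is then a disjoint union of
finitely many Lagrangian sections. Under \eqref{eq-exp}, each lifts to the
graph of an exact form. After shrinking $V$, we obtain functions
$f_i\in C^\infty(B)$ with $f_i(b)=0$, and integers $d_i$, such that
\eqref{eq-union} holds with
\[ O=\pi^{-1}(V),\qquad N_i=\phi_{f_i}(L)[-d_i]. \]
Here we use that brane data on a ball are unique up to shift.

Proposition~\ref{prop-locality} gives $\hbar>0$ and an isomorphism
$N\cong\bigoplus N_i$ modulo $T^\hbar$ over a compact neighbourhood of $b$.
Inside it, choose a polytope $P$ around $b$ on which
$|f_i|\le\epsilon=\hbar/40$. By Lemma~\ref{lem-units}(3), multiplication by
$T^{5\epsilon}$ on $H^1(\cC_P(N_i,N_j)/T^{\hbar/2})$ factors through
\[ H^{1+d_i-d_j}(\cC_P(L,L)/T^{\hbar/2}). \]
This group vanishes for $d_j\le d_i$, by purity.
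Proposition~\ref{prop-lift} now gives $N\cong(\bigoplus N_i,\delta)$, and
$N_i\cong L[-d_i]$ over $\Lambda$. \qed

\begin{cor}\label{cor-free}
With $N$ and $P$ as above, there is a bounded complex $R^\bullet$ of finite
free $A_P$-modules such that
$HF^*_Q(L,N)\cong H^*(R^\bullet\otimes_{A_P}A_Q)$ for all polytopes
$Q\subset P$, compatibly with restriction.
\end{cor}
\begin{proof}
Filter the twisted complex by $d_i$. On the first page of the spectral
sequence for morphisms out of $L$, the term of filtration $d$ is a finite
free $A_Q$-module in total degree $d$. The first differential is obtained
by restriction from $P$. The later ones vanish for degree reasons.
\end{proof}

\section{The mirror space}\label{sec-mirror}

\subsection{The diagonal}

The fibration $\overline M\times M\to B\times B$, with section $L\times L$,
again satisfies (H1)--(H3), and products of polytopes are polytopes. The
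diagonal $\Delta$ is graded and relatively spin. If $J$ has no spheres,
then $\Delta$ bounds no discs for $-J\oplus J$. So $\Delta$ is a brane.

\begin{lem}\label{lem-fold}
For polytopes $Q,Q'$, we have $A_{Q\times Q'}\cong A_Q\hot A_{Q'}$. Up to
shift, both $HF_{Q\times Q}(L\times L,\Delta)$ and
$HF_{Q\times Q}(\Delta,L\times L)$ are isomorphic to $A_Q$, with
$A_Q\hot A_Q$ acting by multiplication. These isomorphisms are compatible
with restriction.
\end{lem}
\begin{proof}
If $(h_k)$ and $(h_k')$ are acceleration data on $B$ for $Q$ and $Q'$, then
$(h_k\oplus h_k')$ is one for $Q\times Q'$. With split Floer data, a curve
with boundary on $L\times L$ is a pair of curves in $M$, the first with
conjugate domain. A boundary condition on $\Delta$ sews the two curves
together. This gives the usual K\"unneth and folding identifications
\cite{WW,Ga}:
\begin{align*}
CF(L\times L,L\times L;h_k\oplus h_k')&=CF(L,L;h_k)\otimes CF(L,L;h_k'),\\
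CF(L\times L,\Delta;h_k\oplus h_k')&\simeq CF(L,L;h_k+h_k'),
\end{align*}
and similarly for $(\Delta,L\times L)$. They preserve energies and respect
continuation. The first identifies the product with that of
$A_Q^{\rm op}\otimes A_{Q'}$. In the second, a triangle unfolds to a disc
with three inputs carrying a model datum, so the action is by left and
right multiplication. For $Q=Q'$, the sums $h_k+h_k'$ form an acceleration
datum for $Q$. Take the direct limit over $k$ modulo $T^E$, and then the
inverse limit over $E$. There are no Tor terms, since the groups are flat
over $\Lambda_0/T^E$ by Lemma~\ref{lem-pure}.
\end{proof}

Grade $\Delta$ so that $HF(L\times L,\Delta)$ lies in degree zero. Call $P$
\emph{small} if $P\times P$ lies in a polytope given by
Theorem~\ref{thm-generation} for $\Delta$. Every point has a neighbourhood
basis of small polytopes. Let $Y_P$ be the Berkovich spectrum of $A_P$. The
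next proposition is close to the homological characterization of affinoid
domains in \cite{BK}.

\begin{prop}\label{prop-domains}
Let $P$ be small, and let $Q,Q',Q_1,\dots,Q_s\subset P$ be polytopes.
\begin{enumerate}
\item $A_P$ is a regular domain of dimension $n$.
\item Restriction identifies $Y_Q$ with an affinoid domain in $Y_P$.
\item If $Q\cap Q'=\emptyset$, then $Y_Q\cap Y_{Q'}=\emptyset$.
\item If $Q\subset\bigcup\inte Q_a$, then $Y_Q\subset\bigcup Y_{Q_a}$.
\item If $Q\subset\inte Q'$, then $Y_Q$ misses the Berkovich boundary of
$Y_{Q'}$, and $Y_{Q'}$ is a neighbourhood of $Y_Q$ in $Y_P$.
\end{enumerate}
\end{prop}

\begin{proof}
Corollary~\ref{cor-free} and Lemma~\ref{lem-fold} give a bounded complex
$R^\bullet$ of finite free $A_P\hot A_P$-modules whose only cohomology is
the diagonal module $A_P$. Tensor it with $A_Q\hot A_{Q'}$ and take
cohomology in degree zero. The result is
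\begin{equation}\label{eq-tensor}
A_Q\hot_{A_P}A_{Q'}\cong HF^0_{Q\times Q'}(L\times L,\Delta).
\end{equation}

(1) Let $\mathfrak m\subset A_P$ be maximal. Its residue field is
$\Lambda$, which is algebraically closed. Both $A_P\hot A_P$ and the
diagonal module are flat over the second factor. So tensoring $R^\bullet$
with $A_P/\mathfrak m$ over that factor gives a bounded complex of finite
free $A_P$-modules with cohomology $A_P/\mathfrak m$. By Serre's criterion,
$A_P$ is regular. Its reduction has connected spectrum and dimension $n$ by
Proposition~\ref{prop-basis}. Hence so does $A_P$, and it is a domain.

(2) For $Q=Q'$, Equation~\eqref{eq-tensor} says that multiplication
$A_Q\hot_{A_P}A_Q\to A_Q$ is an isomorphism. Each fibre algebra
$A'=A_Q/\mathfrak mA_Q$ therefore satisfies $A'\hot A'=A'$, so it is $0$ or
$\Lambda$. The map is thus injective on maximal ideals and surjective on
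completed local rings. By (1) these rings are regular of the same
dimension, so the surjections are isomorphisms. The map is an open
immersion, and its image is an affinoid domain \cite[7.3.3 and
8.2.1]{BGR}.

(3) The right side of \eqref{eq-tensor} vanishes, because $\Delta$ is
disjoint from the support.

(4) Let $\cO$ be the sheaf on $B$ with stalks $\varinjlim A_{Q''}$, over
polytopal neighbourhoods $Q''$; it is the only cohomology sheaf of the
complex $\uC(L,L)$ of the appendix. The polytopes $Q^w$ form a
neighbourhood basis of $Q$. So Lemma~\ref{lem-sheaf} gives
$H^{>0}(Q,\cO)=0$ and $H^0(Q,\cO)=\varinjlim A_{Q^w}$.

Suppose the open subset $Y_Q\setminus\bigcup Y_{Q_a}$ of $Y_Q$ is
non-empty. It then contains a point defined by a maximal ideal
$(f_1,\dots,f_q)\subset A_P$. The $f_i$ generate the unit ideal in every
$A_{Q_a}$, so their Koszul complex is an exact complex of sheaves on $Q$.
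Its terms are acyclic, so its global sections are exact. Thus the $f_i$
generate the unit ideal in $A_Q$, a contradiction.

(5) By \eqref{eq-upper}, the affinoid generators $\zeta_j$ of $A_{Q'}$ have
norm less than one in $A_Q$. Hence $Y_Q$ lies in the interior of $Y_{Q'}$
relative to $\Lambda$. This is contained in the interior relative to $Y_P$,
which is the topological interior \cite[2.5.8 and 2.5.13]{Be}.
\end{proof}

\subsection{Gluing}

For small $P$, let $Y_P^\circ$ be the union of the $Y_Q$ with
$Q\subset\inte P$. By (1) and (5), it is open in $Y_P$, smooth, and without
boundary. For $y\in Y_P^\circ$, there is a unique point $p(y)\in\inte P$
such that $y\in Y_Q$ for every polytopal neighbourhood $Q\subset P$ of
$p(y)$. Existence follows from (4) and compactness, and uniqueness from
(3). For $Q\subset\inte P$ we have
\begin{equation}\label{eq-sandwich}
p^{-1}(\inte Q)\subset Y_Q\subset p^{-1}(Q).
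\end{equation}
The preimage of a compact set is the intersection, over its finite covers
by interiors of polytopes $Q_a$, of the compact sets $\bigcup Y_{Q_a}$. So
$p$ is continuous and proper. It is onto because each $Y_Q$ is non-empty.

For $Q\subset P$, restriction identifies $Y_Q^\circ$ with
$p^{-1}(\inte Q)$, compatibly with further inclusions. The interiors of
small polytopes form a basis of $B$, so the spaces $Y_P^\circ$ glue to
$p\colon Y\to B$. The space $Y$ is smooth, compact, Hausdorff and without
boundary, hence proper. By \eqref{eq-sandwich} and Tate's acyclicity
theorem,
\begin{equation}\label{eq-push}
Rp_*\cO_Y=\cO.
\end{equation}

Finally, let $x_i$ be integral affine coordinates centred at a regular
value. Construct classes $z_i,z_i'$ as in \eqref{eq-monomial} for the
functions $x_i$, with $\rho_i$ vanishing on a fixed neighbourhood. For a
cube $P=\{|x_i|\le r\}$ with $2r<\hbar$, use $z_i$ and $z_i'$ to define the
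functions $\zeta_i^+$ and $\zeta_i^-$ of opposite facets. Then
$|T^{-2r}\zeta_i^+\zeta_i^--1|_P<1$, so $t_i=T^{-r}\zeta_i^+$ is a unit.
The basis of Proposition~\ref{prop-basis} is a small perturbation of the
normalized Laurent monomials in $t$. Hence $Y_P$ is the polyannulus
$e^{-r}\le|t_i|\le e^r$. Estimate \eqref{eq-upper} gives
$\log|t_i|=x_i\circ p$.

This proves Theorem~\ref{thm-mirror}, except for the claim about the
canonical bundle, which is proved at the end of the next section.

\section{The mirror functor}\label{sec-functor}

\subsection{The definition}

The complexes of sheaves $\uC(N,N')$ of the appendix inherit $A_\infty$
operations, by (A1). Let $\mathcal A\subset\uC(L,L)$ consist of the
cochains of negative degree and the cocycles of degree zero. It is an
$A_\infty$ subalgebra, and the projection $\mathcal A\to\cO$ is a strict
homomorphism. By purity, both the inclusion and the projection are
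quasi-isomorphisms. Define $\cF(N)$ to be the bar complex
\[
\cF(N)=\bigoplus_{k\ge0}p^{-1}\bigl(\uC(L,N)\otimes_\Lambda
\mathcal A[1]^{\otimes k}\bigr)\otimes_\Lambda\cO_Y .
\]
Composition on the first factor makes $\cF$ an $A_\infty$ functor to the dg
category of complexes of $\cO_Y$-modules. We follow it by the localization
at quasi-isomorphisms. The stalks of $\mathcal A$ are cohomologically
unital, so the augmentation gives $\cF(L)\simeq\cO_Y$.

\subsection{Proof of Theorem \ref{thm-hms}}

Over $p^{-1}(\inte P)$, the same formula defines a functor on twisted
complexes in $\Fuk_P\otimes\Lambda$. It preserves cones and sends
isomorphisms to quasi-isomorphisms. By Theorem~\ref{thm-generation},
$\cF(N)$ is locally a finite iterated cone of shifts of $\cO_Y$. It is
therefore perfect.

The linear term of $\cF$ gives a map
\begin{equation}\label{eq-sheaf-hms}
\uC(N,N')\longrightarrow Rp_*R\mathcal Hom(\cF N,\cF N').
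\end{equation}
For $N=N'=L$ it is the isomorphism \eqref{eq-push}. Over $\inte P$, the
pairs of twisted complexes for which it is a quasi-isomorphism are closed
under shifts, cones and isomorphisms in each variable. By
Theorem~\ref{thm-generation}, it is a quasi-isomorphism near every point,
for all $N$ and $N'$. Taking hypercohomology over $Q$ and applying
Lemma~\ref{lem-sheaf} gives \eqref{eq-local-hms}. The case $Q=B$ is full
faithfulness. \qed

\subsection{The canonical bundle}

By Lemma~\ref{lem-fold}, the mirror of $\overline M\times M$ is
$Y\times Y$, and $\cF(\Delta)$ is the structure sheaf of the diagonal.
Since $Y$ is smooth, the dual of this sheaf is $\bigwedge^nT_Y[-n]$,
supported on the diagonal. Apply \eqref{eq-sheaf-hms} to the pair
$(\Delta,L\times L)$. Together with Lemma~\ref{lem-fold}, it gives an
isomorphism of $\cO$-modules $p_*\bigwedge^nT_Y\cong\cO$. The corresponding
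global section generates $\bigwedge^nT_Y$ on each affinoid $Y_Q$. Thus the
canonical bundle is trivial, which completes the proof of
Theorem~\ref{thm-mirror}. \qed

\appendix

\section{Descent and sheaf cohomology}

Let $\uC(N,N')$ be the complex of sheaves on $B$ associated with the
presheaf $V\mapsto\cC_{\overline V}(N,N')\otimes\Lambda$.

\begin{lem}\label{lem-sheaf}
For every compact $Q\subset B$, the natural map
\[ \varinjlim_{V\supset Q}HF^*_{\overline V}(N,N')\longrightarrow
\mathbb H^*(Q,\uC(N,N')) \]
is an isomorphism.
\end{lem}
\begin{proof}
Since $B$ has finite dimension, we may compute hypercohomology with a
truncated Godement resolution by soft sheaves. Let $Z(Q)$ be the cohomology
of the cone of the resulting chain map. It satisfies Mayer--Vietoris for
compact sets, by (A3) and softness. It takes decreasing intersections to
direct limits. It vanishes on the empty set, and on points by the
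definition of a stalk.

We show that $Z(Q)=0$ for a subpolyhedron $Q$, by induction on its
dimension. A class in $Z(Q)$ vanishes near each point, hence on every
simplex of a fine triangulation. Distinct simplices meet in polyhedra of
lower dimension. By Mayer--Vietoris and induction, $Z(Q)$ injects into the
sum of the groups of the simplices, so the class is zero. A general compact
set is a decreasing intersection of subpolyhedra.
\end{proof}

\begin{thebibliography}{CDGG}
\bibitem[Ab]{Ab} M. Abouzaid, \emph{Homological mirror symmetry without
correction}, J. Amer. Math. Soc. 34 (2021).
\bibitem[AGV]{AGV} M. Abouzaid, Y. Groman and U. Varolgunes, \emph{Fukaya
category with supports}, arXiv:2609.35565.
\bibitem[AIK]{AIK} A. Altman, A. Iarrobino and S. Kleiman,
\emph{Irreducibility of the compactified Jacobian}, in Real and complex
singularities (Oslo, 1976).
\bibitem[BH]{BH} S. Bai and S. Haney, \emph{On intrinsic homological mirror
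symmetry for toric degenerations}, arXiv:2609.21720.
\b
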